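\documentclass[a4paper]{amsart}
\usepackage{amssymb}

\newcommand*{\A}{\mathcal{A}}
\newcommand*{\B}{\mathcal{B}}
\newcommand*{\T}{\mathcal{T}}
\newcommand*{\X}{\mathcal{X}}
\newcommand*{\CC}{\mathbb{C}}
\newcommand*{\KK}{\mathbb{K}}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\id}{id}
\DeclareMathOperator{\ch}{ch}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{cor}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}

\begin{document}

\title[Entire cyclic cohomology of $C^*$-algebras]{Entire cyclic cohomology of $C^*$-algebras and the bivariant Chern-Connes character}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that bivariant analytic cyclic homology, the bornological form of Connes' entire cyclic cohomology, does not change when a Banach algebra with the precompact bornology is replaced by a smooth subalgebra admitting smoothing operators. It follows that the theory is invariant under continuous homotopies, is $C^*$-stable, and receives a multiplicative Chern-Connes character from the $KK$-theory of arbitrary separable $C^*$-algebras. Under approximation hypotheses we prove that it coincides with local cyclic homology.
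\end{abstract}

\maketitle

\section{Introduction}

Connes defined entire cyclic cohomology by imposing a growth condition on infinite sequences of cochains \cite{Connes}. If this condition is tested on all bounded sets, the entire cyclic cohomology of a nuclear $C^*$-algebra consists of traces only \cite{Khalkhali}. A richer theory is obtained by testing it on compact sets. Both variants are instances of the analytic cyclic homology $HA_*(A,B)$ of bornological algebras \cite{Mthesis}, and they agree for nuclear Fr\'echet algebras. We always use compact sets for Banach and Fr\'echet algebras.

The analytic theory is invariant under smooth homotopies and satisfies excision \cite{Mthesis}, \cite{Pexcision}. It receives a character from $K$-homology \cite{Pbook}, \cite{Mthesis}, and Perrot constructed bivariant characters under summability assumptions \cite{Perrot}. Its basic properties on $C^*$-algebras, namely invariance under continuous homotopies and under tensoring with the compact operators, have remained open. These are the properties needed for a character on all of $KK$-theory. To our knowledge, even the analytic cyclic cohomology of $C[0,1]$ has not been determined.

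Puschnigg circumvented these problems by changing the theory. Following a proposal of Connes and Moscovici \cite{CM} he developed asymptotic cyclic cohomology \cite{Pbook}, and later local cyclic homology $HL_*$ \cite{Plocal}. The good behaviour of $HL_*$ comes from its invariance under suitable dense subalgebras. This result of Puschnigg was recast by Meyer as the isoradial subalgebra theorem \cite{Mbook}, and Voigt extended it to actions of totally disconnected groups in order to construct an equivariant Chern-Connes character \cite{Voigt}. See \cite{DM} for recent work on the local theory. It is known that $HA_*(\CC,B) = HL_*(\CC,B)$ for Fr\'echet algebras with the approximation property \cite{Mbook}. In the first variable the two theories have been compared only for special classes of algebras, such as convolution algebras of compact Lie groups \cite{Mcomp}.

We prove that the analytic theory itself has the missing properties. Our main result, theorem \ref{main}, says that the inclusion of a smooth subalgebra into a Banach algebra is invertible in $HA_0$ whenever there are smoothing operators. We deduce continuous homotopy invariance and $C^*$-stability, and obtain a multiplicative character
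$$
\ch: KK_0(A,B) \rightarrow HA_0(A,B)
$$
for all separable $C^*$-algebras, without summability or approximation assumptions. We also prove
$$
HA_*(A,B) \cong HL_*(A,B)
$$
if $A$ is a separable Banach algebra with the bounded approximation property and $B$ is a Fr\'echet algebra with the approximation property. As a consequence, Connes' original entire cyclic cohomology is dual to $K$-theory for every nuclear Fr\'echet smooth subalgebra of a separable nuclear $C^*$-algebra satisfying the universal coefficient theorem.

Our starting point is the proof of the isoradial subalgebra theorem in \cite[section 9]{Voigt}, and we follow the same paper in passing from there to the character. The curvature of a sequence of smoothing operators $\sigma_k$ tends to zero on compact sets. Hence the induced chain maps are bounded on any given small set for large $k$, and so are the homotopies between them. This produces an inverse in a derived category. We glue these chain maps into a single bounded one. For scalar valued cochains this can be done by truncating the homotopies in higher and higher degrees, a device related to the constructions for $K$-homology in \cite{Pbook}, \cite{Mthesis}. In the bivariant case such a truncation does not control the growth in the target. The new step is to truncate according to the \emph{ratio} of the degrees in the source and in the target.

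The paper is arranged as follows. Section \ref{secX} fixes notation. Section \ref{sechom} contains homotopy formulas and a curvature estimate, and section \ref{secglue} contains the gluing argument. The main theorem is proved in section \ref{secsmooth} and applied to $C^*$-algebras in section \ref{secchern}. Section \ref{seccomp} treats the relation with the local theory and ends with an example showing that the isoradial subalgebra theorem does not hold for $HA_*$ in full generality.

All bornological vector spaces are complex, convex and separated. Fr\'echet spaces carry the precompact bornology, and Banach algebra norms are submultiplicative. Commutators of operators are graded.

\section{The $X$-complex of the analytic tensor algebra} \label{secX}

In this section we recall the analytic theory from \cite{CQ}, \cite{Mthesis} and record how its bornology behaves under rescaling.

Let $A$ be a bornological algebra. For $S \subset A$ we put $S^\infty = \bigcup_{n \geq 1} S^n$. The algebra $A$ is locally multiplicative if for each small set $S$ there is $\epsilon > 0$ such that $(\epsilon S)^\infty$ is small. Let $\Omega A$ be the direct sum of $\Omega^0 A = A$ and the uncompleted spaces $\Omega^n A = A^+ \otimes A^{\otimes n}$ for $n > 0$. An \emph{$S$-monomial} is a form $a_0 da_1 \cdots da_n$ with entries $a_i \in S$, where $a_0$ may be omitted if $n > 0$. We write $\Omega(S)$ for the disked hull of all $S$-monomials. The sets $\Omega(S)$ with $S$ small are a basis of the analytic bornology.

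Let $P_m$ be the projection onto forms of degree less than $m$, so that $P_0 = 0$. A monomial of degree $n$ has $n$ or $n+1$ entries, and at least one. Hence for $\lambda \geq 1$ we have $\lambda \Omega(S) \subset \Omega(\lambda S)$ and
\begin{equation} \label{scale}
P_m \Omega(\lambda S) \subset \lambda^m \Omega(S), \qquad (1 - P_m)\Omega(S) \subset \lambda^{-(m+1)/2}\, \Omega(\lambda S).
\end{equation}

The even forms with the product $x \circ y = xy - dx\,dy$ constitute the analytic tensor algebra $\T A$. As an abstract algebra it is free on the vector space $A$. We abbreviate its $X$-complex by $\X(A)$. The even part of $\X(A)$ is $\T A$ and the odd part is the commutator quotient of $\Omega^1(\T A)$. Writing $D$ for the universal derivation of $\T A$, the boundary is
$$
\partial x = Dx, \qquad \partial(x Dy) = x \circ y - y \circ x.
$$
The assignment $xDa \mapsto x\,da$ for $x \in (\T A)^+$ and $a \in A$ identifies $\X(A)$ with $\Omega A$ as a bornological vector space. In this picture $\partial$ is bounded and has components of degree $\pm 1$. One defines
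$$
HA_*(A,B) = H_*(\Hom(\X(A)^c, \X(B)^c)), \qquad HA^*(A) = HA_*(A,\CC),
$$
where $\Hom$ denotes bounded linear maps and $c$ denotes completion. The completion in the first variable may be dropped. If $A$ is a Fr\'echet algebra in which all bounded sets are precompact, then $HA^*(A)$ is the entire cyclic cohomology of Connes.

\begin{definition}
A bounded linear map $u: \X(A) \rightarrow \X(B)$ is controlled if there is an integer $r$ such that $u(\Omega^n A) \subset \bigoplus_{|m-n| \leq r} \Omega^m B$ for all $n$.
\end{definition}

\begin{lemma} \label{controlled}
Let $u$ be controlled. There are constants $C(\lambda) \geq 1$ with the following property. For each small $S \subset A$ there is a small $T \subset B$ such that $u\,\Omega(\lambda S) \subset C(\lambda)\, \Omega(\lambda T)$ for all $\lambda > 0$.
\end{lemma}
\begin{proof}
Choose $T$ with $u\,\Omega(S) \subset \Omega(T)$. The image of an $S$-monomial with $e$ entries is an absolutely convex combination of $T$-monomials whose number of entries differs from $e$ by at most $r+1$. So we may take $C(\lambda) = \max(\lambda, \lambda^{-1})^{r+1}$.
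\end{proof}

\section{Homotopies and curvature} \label{sechom}

In this section we study the chain maps attached to linear maps which are not multiplicative.

Every linear map $f: A \rightarrow B$ induces a homomorphism $\T f: \T A \rightarrow \T B$ and hence a chain map $f_*: \X(A) \rightarrow \X(B)$. This construction is functorial, but $f_*$ is usually unbounded. If $f$ is a bounded homomorphism, then $f_*$ applies $f$ to each entry of a monomial and is controlled.

We equip $\CC[t]$ with the algebra norm $\|\sum c_i t^i\| = \sum 2^i |c_i|$ and declare all norm bounded subsets to be small. Put $B[t] = B \otimes \CC[t]$. For $0 \leq t \leq 1$ the evaluation maps $e_t: B[t] \rightarrow B$ and their derivatives $\dot e_t$ are equibounded. The next lemma is a form of the homotopy formula of Cuntz and Quillen \cite{CQ}, see also \cite{Mthesis}. We include the proof because we need to know the effect on degrees.

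\begin{lemma} \label{eta}
There is a natural odd controlled map $\eta_B: \X(B[t]) \rightarrow \X(B)$ which vanishes on $\X(B)$ and satisfies $[\partial, \eta_B] = e_{1*} - e_{0*}$.
\end{lemma}
\begin{proof}
We write $F = \T e_t$ and omit the symbol $\circ$. For a word $x = a_1 \cdots a_n$ in the tensor algebra let $a_{<i}$ and $a_{>i}$ be the subwords before and after $a_i$. With the convention $D1 = 0$ define
$$
h_t(x) = \sum_i F(a_{<i})\, \dot e_t(a_i)\, DF(a_{>i}), \qquad h_t(xDa) = F(x)\, \dot e_t(a).
$$
Since $\partial x = \sum_i a_{>i} a_{<i} Da_i$ we obtain
$$
(\partial h_t + h_t \partial)(x) = \sum_i F(a_{<i})\, \dot e_t(a_i)\, F(a_{>i}) = \dot F(x).
$$
In odd degree we have
\begin{align*}
\partial h_t(xDa) &= \dot e_t(a)\, DF(x) + F(x)\, D\dot e_t(a), \\
h_t \partial(xDa) &= \dot F(x)\, De_t(a) - \dot e_t(a)\, DF(x).
\end{align*}
Thus $[\partial, h_t]$ is the derivative of $e_{t*}$. We put $\eta_B = \int_0^1 h_t\, dt$, where the integrand is a polynomial on each element.

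To estimate $h_t$ on even forms, observe that it factors through the derivation $\delta(x) = \sum_i a_{<i} \otimes a_i \otimes a_{>i}$. For $a, b \in B[t]$ with product $ab$ in $B[t]$ one has
$$
\delta(da\,db) = 1 \otimes ab \otimes 1 - 1 \otimes a \otimes b - a \otimes b \otimes 1.
$$
An $S$-monomial $x$ of degree $2n$ is a product of $a_0$ and $n$ factors $da\,db$. So $\delta(x)$ is a sum of at most $3n+1$ terms $\pm x' \otimes a \otimes x''$. Here $a \in S \cup S^2$, and each of $x'$ and $x''$ is a product of at most two $S$-monomials. The total degree of these monomials is $2n$ or $2n-2$. The factor $3n+1$ is absorbed by passing from $S$ to $2S$. Hence $\delta$ is bounded and changes the total degree by a bounded amount. The same is true of the product, of the maps $F$ uniformly in $t$, and of $(x,y) \mapsto xDy$, which is computed from $\delta(y)$ by multiplication. It follows that $\eta_B$ is controlled.
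\end{proof}

For linear maps $f, g, h: A \rightarrow B$ we define
\begin{align*}
H(f,g) &= \eta_B \bigl((1-t) f + t g\bigr)_*, \\
K(f,g,h) &= \eta_B\, \eta_{B[s]} \bigl((1-t)(1-s) f + (1-t)s\, g + t h\bigr)_*.
\end{align*}
In the second formula $\eta_{B[s]}$ removes the variable $t$ and $\eta_B$ removes $s$. For homomorphisms $u$ and $v$, naturality gives $u_* H(f,g) v_* = H(ufv, ugv)$.

\begin{lemma} \label{HK}
We have $[\partial, H(f,g)] = g_* - f_*$ and
$$
[\partial, K(f,g,h)] = H(f,g) + H(g,h) - H(f,h).
$$
\end{lemma}
\begin{proof}
The first relation is immediate. For the second we use
$$
[\partial, \eta_B \eta_{B[s]}] = [\partial, \eta_B]\, \eta_{B[s]} - \eta_B\, [\partial, \eta_{B[s]}].
$$
By naturality, the evaluations at $s = 1$ and $s = 0$ in the first term contribute $H(g,h) - H(f,h)$. The second term contributes $H(f,g) - H(h,h)$, and $H(h,h) = 0$.
\end{proof}

The curvature of $f$ is $\omega_f(a,b) = f(ab) - f(a)f(b)$. We need a quantitative version of the boundedness criterion in \cite[section 9]{Voigt}.

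\begin{lemma} \label{curv}
Let $f: A \rightarrow B$ be linear and $S \subset A$. If $T \subset B$ contains $f(S)$ and $(2\omega_f(S,S))^\infty$, then
$$
f_* \Omega(S) \subset \Omega\bigl(3(T \cup T^2 \cup T^3)\bigr).
$$
\end{lemma}
\begin{proof}
Put $Z = 2\omega_f(S,S)$ and $E = 3(T \cup T^2 \cup T^3)$. Let $M \subset (\T B)^+$ be the disked hull of the forms $v\xi$, where
$$
v \in (Z^\infty \cup \{1\}) \cdot (f(S) \cup \{1\}), \qquad \xi = db_1 \cdots db_{2m}, \quad b_i \in E, \quad m \geq 0.
$$
For $a, b \in S$ we have $\T f(da\,db) = \frac{1}{2} z + dx\,dy$ with $z \in Z$, $x = f(a)$ and $y = f(b)$. Moreover
$$
(\tfrac{1}{2} z + dx\,dy) \circ v\xi = \tfrac{1}{2}(zv)\xi + \bigl(-\tfrac{1}{2}dz\,dv + dx\,d(yv) - d(xy)\,dv + x\,dy\,dv\bigr)\xi.
$$
The first term lies in $\frac{1}{2}M$ and each of the other four lies in $\frac{1}{9}M$. So left multiplication by $\T f(da\,db)$ preserves $M$, and it never produces the generator $1$. Starting from $1 \in M$ we conclude that $\T f(da_1 \cdots da_{2n})$ lies in $M \cap \Omega(E)$ for $n > 0$ and $a_i \in S$. A leading entry $a_0$ is handled by
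$$
f(a_0) \circ v\xi = (f(a_0)v)\xi - df(a_0)\,dv\,\xi \in (\tfrac{1}{3} + \tfrac{1}{9})\,\Omega(E).
$$
Finally, on odd forms we have $f_*(w\,da) = \T f(w)\, df(a)$.
\end{proof}

\section{Admissible sequences and gluing} \label{secglue}

In this section we show how to produce a bounded map from a sequence of maps which is only eventually bounded on each small set. Families of this kind are the basic objects of the asymptotic theory \cite{Pbook}.

Let $A$ and $B$ be bornological algebras, and let $Y$ be either $\X(B)$ or $\X(B)^c$. In the second case we understand by $\Omega(T) \subset Y$ the image of the closure of $\Omega(T)$ in the completion of the normed space spanned by this disk. These sets form a basis of the bornology of $Y$. The relations (\ref{scale}) and lemma \ref{controlled} remain valid for them by continuity.

\begin{definition} \label{defadm}
A linear map $f: \X(A) \rightarrow Y$ has positive radius if for each small $S \subset A$ there is $\epsilon > 0$ such that $f\,\Omega(\epsilon S)$ is small. A sequence $(f_k)_{k \geq 1}$ of maps of positive radius is admissible if there are constants $\lambda_k \geq 1$ with the following property. For each small $S \subset A$ there is a small $T \subset B$ such that
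$$
f_k\, \Omega(S) \subset \Omega(\lambda_k T)
$$
for almost all $k$. The sequence is uniformly admissible if one can take $\lambda_k = 1$.
\end{definition}

It is essential that the constants $\lambda_k$ do not depend on $S$. Admissible sequences form a vector space. By lemma \ref{controlled} they are preserved under composition with controlled maps on either side, and hence under $[\partial, -]$. Uniformly admissible sequences are also preserved under composition with arbitrary bounded maps on the left. A constant sequence is admissible if and only if its term is bounded.

\begin{prop} \label{ML}
For every admissible sequence $(h_k)$ there is an admissible sequence $(R_k)$ of the same parity such that $R_k - R_{k+1} = h_k$ for all $k$.
\end{prop}
\begin{proof}
For a linear map $f: \X(A) \rightarrow Y$ and an integer $N \geq 1$ define
$$
(Q_N f)(w) = P_{\lfloor n/N \rfloor} f(w), \qquad w \in \Omega^n A.
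$$
This map vanishes in degrees $n < N$. We claim the following.
\begin{itemize}
\item[a)] If $f$ has positive radius, then $f - Q_N f$ is bounded.
\item[b)] If $f\,\Omega(2S) \subset \Omega(\lambda T)$ with $1 \leq \lambda \leq 2^{N/2}$, then $(Q_N f)\,\Omega(S) \subset 2^{-N/2}\,\Omega(T)$.
\end{itemize}
Let $w$ be an $S$-monomial of degree $n$ and put $m = \lfloor n/N \rfloor$. For a) choose $\epsilon \leq 1$ and a small set $T$ with $f\,\Omega(\epsilon S) \subset \Omega(T)$. Then $f(w) \in \epsilon^{-n-1}\Omega(T)$. Since $N(m+1) \geq n+1$, the second relation in (\ref{scale}) gives
$$
(1 - P_m) f(w) \in \epsilon^{N(m+1) - n - 1}\, \Omega(\epsilon^{-2N} T) \subset \Omega(\epsilon^{-2N} T).
$$
For b) we may assume $n \geq N$. The first relation in (\ref{scale}) gives
$$
P_m f(w) \in 2^{-n} \lambda^m\, \Omega(T) \subset 2^{-n/2}\, \Omega(T) \subset 2^{-N/2}\, \Omega(T).
$$

Now let $\lambda_k$ be constants for $(h_k)$ and choose integers $N_k \geq 2k$ with $2^{N_k/2} \geq \lambda_k$. Put
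$$
R_k = \sum_{j \geq k} Q_{N_j} h_j - \sum_{j < k} (h_j - Q_{N_j} h_j).
$$
The first sum is finite in each degree, and $R_k - R_{k+1} = h_k$.

Given a small set $S$, choose $T$ and $k_0$ with $h_j \Omega(2S) \subset \Omega(\lambda_j T)$ for $j \geq k_0$. Let $k \geq k_0$. By b) the first sum maps $\Omega(S)$ into $\Omega(T)$. In the second sum, a term with $j \geq k_0$ maps $\Omega(S)$ into $\Omega(\lambda_j T)$. By a) the terms with $j < k_0$ together map $\Omega(S)$ into $\Omega(T')$ for a small set $T'$ independent of $k$. Hence
$$
R_k\, \Omega(S) \subset \Omega(\lambda_k' (T \cup T')), \qquad \lambda_k' = (k+1) \max_{j \leq k} \lambda_j,
$$
and $\lambda_k'$ is independent of $S$. For $k < k_0$ the formula $R_k = R_{k_0} + \sum_{k \leq j < k_0} h_j$ shows that $R_k \Omega(\epsilon S)$ is small for some $\epsilon > 0$. So each $R_k$ has positive radius.
\end{proof}

\begin{cor}[Gluing] \label{glue}
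Let $(M_k)$ and $(h_k)$ be admissible sequences such that $M_{k+1} - M_k = [\partial, h_k]$. With $(R_k)$ as in proposition \ref{ML}, the map
$$
M = M_k + [\partial, R_k]
$$
is independent of $k$ and bounded. It satisfies $[\partial, M] = [\partial, M_k]$.
\end{cor}
\begin{proof}
The right hand side is an admissible sequence whose consecutive differences vanish.
\end{proof}

\section{The smooth subalgebra theorem} \label{secsmooth}

In this section we prove the main result. We use a uniform variant of the notion of an isoradial subalgebra, modelled on differential seminorms \cite{BC}.

\begin{definition} \label{defsmooth}
Let $A$ be a Banach algebra. A smooth subalgebra of $A$ is a Fr\'echet algebra $\A$, continuously and densely embedded in $A$, for which there is $\theta > 0$ with the following property. For each continuous seminorm $p$ on $\A$ there is a continuous seminorm $q$ such that $p$ is bounded on
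$$
\{x \in \A \mid \|x\|_A \leq \theta, \; q(x) \leq C\}^\infty
$$
for every $C > 0$.
\end{definition}

A Banach algebra is a smooth subalgebra of itself. Another example is the inclusion $C^\infty([0,1],B) \subset C([0,1],B)$ for a Banach algebra $B$. Indeed, let $p$ be the $C^r$-norm and assume $\|x_i\| \leq 1/2$ and $p(x_i) \leq C$ with $C \geq 1$. Then the Leibniz rule gives $p(x_1 \cdots x_n) \leq n^r (2C)^r 2^{-n}$. The same argument applies to the smooth vectors for a strongly continuous isometric action of a Lie group.

Let $Z \subset \A$ be precompact with $\|z\|_A \leq \theta/2$ for all $z \in Z$. Then $(2Z)^\infty$ is bounded in $\A$. So the precompact sets $Z^n$ tend to zero, and $Z^\infty$ is precompact. In particular $\A$ is locally multiplicative, and so are $\A[t]$ and $\A[s][t]$.

Now let $\B$ be a smooth subalgebra of a Banach algebra $B$, and let $u: D \rightarrow B$ be a bounded homomorphism from a bornological algebra $D$. A sequence of bounded linear maps $f_k: D \rightarrow \B$ is called an \emph{approximation} of $u$ if it satisfies two conditions.
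\begin{itemize}
\item[a)] The maps $f_k$ converge to $u$ in the norm of $B$, uniformly on small sets.
\item[b)] For each continuous seminorm $q$ on $\B$ there are constants $c_k$ such that every small set $S$ satisfies $\sup q(f_k(S)) \leq c_k$ for almost all $k$.
\end{itemize}
If $D$ is a Banach algebra then b) is automatic, since we may take $c_k$ to be $k$ times the operator seminorm of $f_k$. For a constant sequence b) holds with $c_k = k$.

\begin{lemma} \label{approx}
Let $(f_k)$, $(g_k)$ and $(h_k)$ be approximations of the same homomorphism. Then $(f_{k*})$, $(H(f_k,g_k))$ and $(K(f_k,g_k,h_k))$ are admissible sequences of maps $\X(D) \rightarrow \X(\B)$. If $\B = B$, they are uniformly admissible.
\end{lemma}
\begin{proof}
Since the maps $\eta$ are controlled, it suffices to consider $(L_{k*})$ for a finite sum $L_k = \sum_i f_k^i \otimes \pi_i$. Here the $(f_k^i)$ are approximations of $u$ and the $\pi_i$ are fixed polynomials, in at most two variables, with sum $1$. The target of $L_k$ is locally multiplicative and curvature is bilinear. Hence $L_{k*}$ has positive radius by lemma \ref{curv}.

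Let $U$ be the unit ball of the polynomial algebra and put $\gamma = \sum_i \|\pi_i\|$. We have
$$
\omega_{L_k}(x,y) = \sum_{i,j} \bigl(f_k^i(xy) - f_k^i(x) f_k^j(y)\bigr) \otimes \pi_i \pi_j.
$$
For a small set $S \subset D$ define
$$
Z_k = 2\gamma^2 \bigcup_{i,j}\{f_k^i(xy) - f_k^i(x) f_k^j(y) \mid x, y \in S\}, \qquad E_k = Z_k^\infty \cup \bigcup_i \gamma f_k^i(S).
$$
The disked hull of $E_k \otimes U$ contains $L_k(S)$ and $(2\omega_{L_k}(S,S))^\infty$. By lemma \ref{curv} it therefore suffices to find $\mu_k \geq 1$, independent of $S$, such that $\bigcup_{k \geq k_0} \mu_k^{-1} E_k$ is precompact in $\B$ for some $k_0$. Then $\lambda_k = \mu_k^3$ will serve in definition \ref{defadm}.

Each $Z_k$ is precompact in $\B$, and these sets tend to zero in $B$ by a). So $E_k$ is precompact for all $k$ beyond some $k_0$. Let $p_1 \leq p_2 \leq \cdots$ define the topology of $\B$. By continuity of the product, the sets $Z_k$ obey bounds as in b). Definition \ref{defsmooth} then provides constants $\beta_{r,k}$, independent of $S$, such that for each $r$ we have $\sup p_r(E_k) \leq \beta_{r,k}$ for almost all $k$. Put
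$$
\mu_k = k\bigl(1 + \max_{r \leq k} \beta_{r,k}\bigr).
$$
The precompact sets $\mu_k^{-1} E_k$ for $k \geq k_0$ tend to zero in every $p_r$, so their union is precompact.

If $\B = B$, then $\bigcup_k f_k^i(S)$ and $\bigcup_k Z_k$ are precompact by a). For large $k_0$ the set $(\bigcup_{k \geq k_0} Z_k)^\infty$ is precompact as well, and we can take $\mu_k = 1$.
\end{proof}

\begin{theorem} \label{main}
Let $\iota: \A \rightarrow A$ be a smooth subalgebra of a Banach algebra. Assume that there are continuous linear maps $\sigma_k: A \rightarrow \A$ such that $\iota\sigma_k(a) \rightarrow a$ for every $a \in A$. Then $\iota_*: \X(\A) \rightarrow \X(A)$ is a bounded homotopy equivalence. In particular, the class of $\iota$ in $HA_0(\A,A)$ has an inverse.
\end{theorem}
\begin{proof}
By the Banach-Steinhaus theorem the convergence is uniform on precompact sets. So $(\sigma_k)$ and $(\sigma_{k+1})$ are approximations of $\id_A$. By lemma \ref{approx} the sequences $(\sigma_{k*})$ and $H_k = H(\sigma_k, \sigma_{k+1})$ are admissible. Corollary \ref{glue} yields an admissible sequence $(G_k)$ with $G_k - G_{k+1} = H_k$ such that
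$$
\Phi = \sigma_{k*} + [\partial, G_k]
$$
is a bounded chain map $\X(A) \rightarrow \X(\A)$ independent of $k$.

Put $\tau_k = \sigma_k \iota$. Both $(\tau_k)$ and the constant sequence $\id_\A$ are approximations of $\iota$. Hence
$$
M_k = H(\tau_k, \id) - G_k \iota_*
$$
is admissible. By lemma \ref{HK} we have $[\partial, M_k] = \id - \Phi\iota_*$ and
$$
M_{k+1} - M_k = H(\tau_{k+1}, \id) - H(\tau_k, \id) + H(\tau_k, \tau_{k+1}) = [\partial, K(\tau_k, \tau_{k+1}, \id)].
$$
The sequence $(K(\tau_k, \tau_{k+1}, \id))$ is admissible too. Corollary \ref{glue} now gives a bounded map $M$ with $[\partial, M] = \id - \Phi\iota_*$.

For the other composition we regard $A$ as a smooth subalgebra of itself. Put $\tau_k = \iota\sigma_k$ and $M_k = H(\tau_k, \id) - \iota_* G_k$. The same computation gives a bounded homotopy between $\id$ and $\iota_*\Phi$.
\end{proof}

If $A$ is separable with the bounded approximation property, then $\id_A$ is the pointwise limit of a sequence of finite rank operators. After a small perturbation these take values in any prescribed dense subspace. We obtain the following consequence.

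\begin{cor} \label{corbap}
Let $A$ be a separable Banach algebra with the bounded approximation property. Then the inclusion of every smooth subalgebra $\A$ is invertible in $HA_0(\A,A)$. In particular, restriction defines an isomorphism $HA^*(A) \cong HA^*(\A)$.
\end{cor}

\section{Homotopy invariance, stability and the Chern-Connes character} \label{secchern}

In this section we apply theorem \ref{main} to $C^*$-algebras. We use three results of Meyer \cite{Mthesis}, \cite{Mbook}, see also \cite[section 7]{Voigt}. The theory $HA_*$ is invariant under smooth homotopies. The corner embedding of a Banach algebra $B$ into the algebra $\KK^\infty(B)$ of rapidly decreasing matrices over $B$ is invertible in $HA_0$. Finally, extensions with a bounded linear splitting induce six-term exact sequences in both variables.

\begin{theorem}[Homotopy invariance] \label{homotopy}
Continuously homotopic bounded homomorphisms between Banach algebras $A$ and $B$ define the same element of $HA_0(A,B)$.
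\end{theorem}
\begin{proof}
The Bernstein operators
$$
(\sigma_k x)(t) = \sum_{j=0}^k \binom{k}{j} t^j (1-t)^{k-j} x(j/k)
$$
satisfy the hypothesis of theorem \ref{main} for $\iota: C^\infty([0,1],B) \rightarrow C([0,1],B)$. The evaluations at $0$ and $1$ become smoothly homotopic after composition with $\iota$. Since the class of $\iota$ is invertible, they agree in $HA_0(C([0,1],B),B)$.
\end{proof}

\begin{theorem}[Stability] \label{stability}
Let $\KK$ be the algebra of compact operators on $l^2(\mathbb{N})$. For every $C^*$-algebra $B$ the corner embedding into the $C^*$-tensor product $B \otimes \KK$ is invertible in $HA_0(B, B \otimes \KK)$.
\end{theorem}
\begin{proof}
Let $\Lambda$ be the diagonal matrix with entries $1, 2, 3, \dots$. The topology of $\KK^\infty(B)$ is defined by the norms $p_r(x) = \|\Lambda^r x \Lambda^r\|$. For $n \geq 2$ we have
$$
p_r(x_1 \cdots x_n) \leq p_r(x_1)\, \|x_2\| \cdots \|x_{n-1}\|\, p_r(x_n).
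$$
So $\KK^\infty(B)$ is a smooth subalgebra of $B \otimes \KK$. Theorem \ref{main} applies, with $\sigma_k$ the compression to the upper left $k \times k$ block. Hence both maps in $B \rightarrow \KK^\infty(B) \rightarrow B \otimes \KK$ are invertible in $HA_0$.
\end{proof}

\begin{theorem} \label{character}
For separable $C^*$-algebras there is a unique family of additive maps
$$
\ch: KK_0(A,B) \rightarrow HA_0(A,B)
$$
which sends Kasparov products to composition products and the class of a $*$-homomorphism to its class in $HA_0$.
\end{theorem}
\begin{proof}
The groups $HA_0(A,B)$ are the morphism groups of an additive category. The canonical functor from separable $C^*$-algebras to this category is homotopy invariant and stable by theorems \ref{homotopy} and \ref{stability}, and split exact by excision. By Higson's theorem \cite{Higson}, every functor with these three properties factors uniquely through $KK_0$.
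\end{proof}

By theorem \ref{homotopy} the cone of $A$ is a zero object for $HA_*$. So excision gives $HA_1(A,B) \cong HA_0(SA,B)$ for the suspension $SA$. Since $KK_1(A,B) \cong KK_0(SA,B)$, we obtain a natural character in the odd case as well.

\section{The relation with local cyclic homology} \label{seccomp}

In this section we identify the analytic theory with the local one and draw some conclusions for entire cyclic cohomology.

We recall what is needed from \cite{Mbook} and \cite[sections 4 and 8]{Voigt}. A bounded chain map of complete complexes is a local homotopy equivalence if and only if it induces isomorphisms on $H_*(\Hom(E,-))$ for all complexes $E$ of Banach spaces. A complex $P$ is locally projective if $\Hom(P,-)$ turns local homotopy equivalences into quasi-isomorphisms. Complexes of Banach spaces are locally projective, and this property passes to direct sums and mapping cones. A local homotopy equivalence between locally projective complexes is a homotopy equivalence.

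For a small disk $W \subset \X(A)$ with $\partial W \subset W$ let $\langle W \rangle$ be the normed complex spanned by $W$. Now let $A$ and $B$ be Fr\'echet algebras with the approximation property. Then the inductive system of the completions $\langle W \rangle^c$ is essentially injective, so that
\begin{equation} \label{limit}
\Hom(E, \X(A)^c) = \varinjlim_W \Hom(E, \langle W \rangle^c)
\end{equation}
for every complex $E$ of Banach spaces. Moreover the derived completions occurring in the definition of $HL_*$ are locally homotopy equivalent to the ordinary ones. Hence
$$
HL_*(A,B) = H_*(\Hom(P, \X(B)^c))
$$
for any local homotopy equivalence $\pi: P \rightarrow \X(A)^c$ with $P$ locally projective. Composition with $\pi$ is the canonical map $HA_*(A,B) \rightarrow HL_*(A,B)$. It respects products and classes of homomorphisms.

\begin{theorem} \label{comparison}
Let $A$ be a separable Banach algebra with the bounded approximation property, and let $B$ be a Fr\'echet algebra with the approximation property. Then the canonical map $HA_*(A,B) \rightarrow HL_*(A,B)$ is an isomorphism.
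\end{theorem}

We begin by constructing a countable resolution. Choose finite rank operators $\sigma_k$ on $A$ converging pointwise to the identity, and put
$$
H_k = H(\sigma_k, \sigma_{k+1}), \qquad J_k = H(\sigma_k, \id), \qquad K_k = K(\sigma_k, \sigma_{k+1}, \id).
$$
These sequences are uniformly admissible by lemma \ref{approx}.

\begin{lemma} \label{disks}
There are small disks $W_1 \subset W_2 \subset \cdots$ in $\X(A)$ with $\partial W_k \subset W_k$, and integers $l(1) < l(2) < \cdots$, with the following properties.
\begin{itemize}
\item[a)] Let $S \subset A$ be small. For almost all $k$ the maps $\sigma_{k*}$ and $H_k$ send $\Omega(S)$ into $W_k$. For each $k$ they send $\Omega(\epsilon S)$ into $W_k$ for some $\epsilon > 0$.
\item[b)] For $l \geq l(k)$ the maps $\sigma_{l*}$ and $H_l$ send $W_k$ into $W_l$. Moreover $J_{l(k)}$ sends $W_k$ into $W_{k+1}$.
\end{itemize}
\end{lemma}
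\begin{proof}
Let $V_k$ be the finite dimensional space spanned by the ranges of $\sigma_k$ and $\sigma_{k+1}$ and the products of two elements of these ranges. The set
$$
\{v \in V_k \mid \|v\| \leq k\} \cup \{v \in V_k \mid \|v\| \leq 1/2\}^\infty
$$
is precompact. Consider the set $E_k$ attached to $S$ and $L_k = (1-t)\sigma_k + t\sigma_{k+1}$ in the proof of lemma \ref{approx}. It is contained in the displayed set for almost all $k$, and for any fixed $k$ if $S$ is replaced by a small multiple. Lemmas \ref{curv} and \ref{eta} thus give small sets $W_k^0$ satisfying a).

We now choose $W_k \supset W_k^0$ inductively. Given $W_k$, take $l(k)$ larger than the preceding integers and so large that $J_{l(k)} W_k$ is small and that $\sigma_{l*}$ and $H_l$ send $W_k$ into $W_l^0$ for $l \geq l(k)$. Then include $J_{l(k)} W_k$ in $W_{k+1}$. Invariance under $\partial$ is achieved by passing from a disk $W$ to $W + \partial W$.
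\end{proof}

Put $X_k = \langle W_k \rangle$ and let $P$ be the mapping telescope of $X_1^c \rightarrow X_2^c \rightarrow \cdots$. Thus $P$ is the direct sum of two copies of each $X_k^c$. Their inclusions $j_k$ and $e_k$ are even and odd, respectively, and satisfy
$$
[\partial, j_k] = 0, \qquad [\partial, e_k] = j_{k+1} - j_k,
$$
where we suppress the structure maps. The complex $P$ is locally projective. Define $\pi: P \rightarrow \X(A)^c$ by letting $\pi j_k$ be the canonical map and $\pi e_k = 0$.

By lemma \ref{disks} a) the maps $\sigma_{k*}$ and $H_k$ take values in $X_k$. So we have linear maps
$$
\tilde\sigma_k = j_k \sigma_{k*}, \qquad \tilde H_k = j_{k+1} H_k + e_k \sigma_{k*}
$$
from $\X(A)$ to $P$. They lift $\sigma_{k*}$ and $H_k$, and $[\partial, \tilde H_k] = \tilde\sigma_{k+1} - \tilde\sigma_k$. By lemma \ref{disks} b) the formulas
$$
\psi j_k = \tilde\sigma_{l(k)}, \qquad \psi e_k = \sum_{l(k) \leq l < l(k+1)} \tilde H_l
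$$
on $X_k$ determine a bounded chain map $\psi: P \rightarrow P$.

\begin{lemma} \label{resolution}
The map $\pi$ is a local homotopy equivalence, and $\psi$ is a homotopy equivalence.
\end{lemma}
\begin{proof}
Let $E$ be a complex of Banach spaces. The homology of $\Hom(E,P)$ is the direct limit of the homologies of $\Hom(E,X_k^c)$. We compare this with (\ref{limit}).

Given $W$, the map $\sigma_{l*}: \langle W \rangle \rightarrow X_l$ is bounded for large $l$, and $J_l$ is a bounded homotopy from it to the inclusion inside some larger $\langle W' \rangle$. So $\pi$ is surjective on homology.

Next, for $l \geq \max(l(k), k+1)$ the operator
$$
J_{l(k)} - \sum_{l(k) \leq i < l} H_i
$$
is a bounded homotopy from $\sigma_{l*}: X_k \rightarrow X_l$ to the inclusion. A class over $X_k^c$ which vanishes over some $\langle W \rangle^c$ is annihilated by $\sigma_{l*}$ for large $l$. Hence it vanishes over $X_l^c$, and $\pi$ is injective on homology.

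Finally, $J_{l(k)}$ shows that $\psi j_k$ is homotopic to $j_k$. So $\psi$ induces the identity on $H_*(\Hom(E,P))$. Since $P$ is locally projective, $\psi$ is a homotopy equivalence.
\end{proof}

\begin{proof}[Proof of theorem \ref{comparison}]
Put $Y = \X(B)^c$. We first note that $(v\tilde\sigma_k)$ and $(v\tilde H_k)$ are admissible for every bounded linear map $v: P \rightarrow Y$. Indeed, by lemma \ref{disks} a) these maps have positive radius, and for almost all $k$ they send $\Omega(S)$ into $\Omega(T_k)$ with a precompact set $T_k \subset B$ independent of $S$. As $B$ is metrizable, there are $\lambda_k \geq 1$ such that $\bigcup_k \lambda_k^{-1} T_k$ is precompact.

We treat even classes. The odd case follows by shifting the grading of $Y$.

For injectivity let $g: \X(A)^c \rightarrow Y$ be a bounded chain map such that $g\pi = [\partial, v]$ with $v$ bounded. The sequence $M_k = gJ_k + v\tilde\sigma_k$ is admissible, and $[\partial, M_k] = g$. Using lemma \ref{HK} and the relation $[\partial, v\tilde H_k] = gH_k - v(\tilde\sigma_{k+1} - \tilde\sigma_k)$ we find
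$$
M_{k+1} - M_k = [\partial, gK_k - v\tilde H_k].
$$
The sequence $(gK_k - v\tilde H_k)$ is admissible. By corollary \ref{glue} the map $g$ is the boundary of a bounded map.

For surjectivity let $f: P \rightarrow Y$ be a bounded chain map. Corollary \ref{glue} gives an admissible sequence $(G_k)$ with $G_k - G_{k+1} = f\tilde H_k$ and a bounded chain map
$$
\Phi = f\tilde\sigma_k + [\partial, G_k]: \X(A) \rightarrow Y.
$$
The map $G_l$ is bounded on $X_k$ for large $l$, and $f\tilde H_l$ is bounded on $X_k$ for all $l \geq l(k)$. Hence $G_{l(k)}$ is bounded on $X_k$. Define a bounded map $\Gamma: P \rightarrow Y$ by $\Gamma j_k = G_{l(k)}$ and $\Gamma e_k = 0$. On $X_k$ we have
$$
[\partial, \Gamma] j_k = \Phi - f\psi j_k, \qquad [\partial, \Gamma] e_k = G_{l(k+1)} - G_{l(k)} = -f\psi e_k.
$$
Thus $\Phi\pi = f\psi + [\partial, \Gamma]$. By lemma \ref{resolution} every class in $HL_0(A,B)$ is represented by a map of the form $f\psi$. This finishes the proof.
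\end{proof}

Calculations in the local theory now carry over to the analytic theory.

\begin{cor} \label{uct}
Let $A$ and $B$ be separable $C^*$-algebras satisfying the universal coefficient theorem. Then $\ch$ induces an isomorphism $K_*(A) \otimes \CC \cong HA_*(\CC,A)$, and the composition product induces an isomorphism of graded vector spaces
$$
HA_*(A,B) \cong \Hom_{\mathbb{Z}}(K_*(A), K_*(B) \otimes \CC).
$$
\end{cor}
\begin{proof}
Both algebras are $KK$-equivalent to separable commutative $C^*$-algebras \cite{RS}. By theorem \ref{character} we may therefore assume that they are commutative. Then they have the bounded approximation property, and theorem \ref{comparison} applies. The comparison map intertwines the characters on $K_0$, because these are determined by homomorphisms $\CC \rightarrow M_n(A^+)$. For $K_1$ one passes to $SA$. So both assertions reduce to the same assertions for $HL_*$, which form the universal coefficient theorem in \cite[chapter 7]{Mbook}.
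\end{proof}

For instance, $HA^*(C(M))$ is the $\mathbb{Z}/2$-graded homology with complex coefficients of $M$ for every finite complex $M$. Nuclear $C^*$-algebras have the bounded approximation property, so corollaries \ref{corbap} and \ref{uct} also give a statement about the original theory of Connes.

\begin{cor}
Let $A$ be a separable nuclear $C^*$-algebra satisfying the universal coefficient theorem. Let $\A \subset A$ be a smooth subalgebra which is a nuclear Fr\'echet space. Then the entire cyclic cohomology of $\A$ is isomorphic to $\Hom_{\mathbb{Z}}(K_*(A), \CC)$.
\end{cor}

We do not know whether the approximation hypotheses in theorem \ref{comparison} are necessary. Metrizability of the subalgebra cannot be dropped from theorem \ref{main}. To see this, let $c_{00} \subset c_0$ be the algebra of finitely supported sequences with the fine bornology. The inclusion $\iota$ is invertible in $HL_0$ by the isoradial subalgebra theorem.

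\begin{prop}
The inclusion $\iota: c_{00} \rightarrow c_0$ is not invertible in $HA_0(c_{00}, c_0)$.
\end{prop}
\begin{proof}
The $j$-th coordinate defines a character of $\T c_{00}$ and hence a cocycle $t_j$ on $\X(c_{00})^c$. Its class is nonzero, since it restricts to the generator of $HA^0(\CC)$ on the $j$-th summand. On any small set almost all $t_j$ vanish.

Let $\Phi: \X(c_0)^c \rightarrow \X(c_{00})^c$ be a bounded chain map. If $\delta_i$ denotes the standard basis, then $S = \{\delta_i/i \mid i \geq 1\}$ is precompact in $c_0$. So $t_j\Phi$ vanishes on $\Omega(S)$ for large $j$. Since $\Omega(S)$ spans the image of $\X(c_{00})$, we get $t_j\Phi\iota_* = 0$ for these $j$. Therefore $\Phi\iota_*$ is not homotopic to the identity.
\end{proof}

\begin{thebibliography}{99}

\bibitem{BC} B. Blackadar, J. Cuntz, Differential Banach algebra norms and smooth subalgebras of $C^*$-algebras, J. Operator Theory 26 (1991), 255--282.

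\bibitem{Connes} A. Connes, Entire cyclic cohomology of Banach algebras and characters of $\theta$-summable Fredholm modules, $K$-Theory 1 (1988), 519--548.

\bibitem{CM} A. Connes, H. Moscovici, Cyclic cohomology, the Novikov conjecture and hyperbolic groups, Topology 29 (1990), 345--388.

\bibitem{CQ} J. Cuntz, D. Quillen, Cyclic homology and nonsingularity, J. Amer. Math. Soc. 8 (1995), 373--442.

\bibitem{DM} A. Datta, D. Mukherjee, Bivariant $K$-theory for bornological algebras, arXiv:2611.28329.

\bibitem{Higson} N. Higson, A characterization of $KK$-theory, Pacific J. Math. 126 (1987), 253--276.

\bibitem{Khalkhali} M. Khalkhali, Algebraic connections, universal bimodules and entire cyclic cohomology, Comm. Math. Phys. 161 (1994), 433--446.

\bibitem{Mthesis} R. Meyer, Analytic cyclic cohomology, thesis, M\"unster, 1999, arXiv:math/9906205.

\bibitem{Mcomp} R. Meyer, Comparisons between periodic, analytic and local cyclic cohomology, preprint, 2002.

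\bibitem{Mbook} R. Meyer, Local and analytic cyclic homology, EMS Tracts in Mathematics 3, European Mathematical Society, 2007.

\bibitem{Perrot} D. Perrot, A bivariant Chern character for families of spectral triples, Comm. Math. Phys. 231 (2002), 45--95.

\bibitem{Pbook} M. Puschnigg, Asymptotic cyclic cohomology, Lecture Notes in Mathematics 1642, Springer, 1996.

\bibitem{Pexcision} M. Puschnigg, Excision in cyclic homology theories, Invent. Math. 143 (2001), 249--323.

\bibitem{Plocal} M. Puschnigg, Diffeotopy functors of ind-algebras and local cyclic cohomology, Doc. Math. 8 (2003), 143--245.

\bibitem{RS} J. Rosenberg, C. Schochet, The K\"unneth theorem and the universal coefficient theorem for Kasparov's generalized $K$-functor, Duke Math. J. 55 (1987), 431--474.

\bibitem{Voigt} C. Voigt, Equivariant local cyclic homology and the equivariant Chern-Connes character, Doc. Math. 12 (2007), 313--359.

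\end{thebibliography}

\end{document}
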